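\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\RGt}{\mathbf{R}\widetilde{\Gamma}}
\newcommand{\Ht}{\widetilde{H}}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Fil}{Fil}
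\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Symmetric powers in two variables]{Two-variable Iwasawa theory
for symmetric powers of CM modular forms at nonsplit primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R23, 11F80, 11F67}
\keywords{Main Conjectures, CM modular forms, symmetric powers,
finite-slope Selmer modules, two-variable $p$-adic $L$-functions}

\begin{abstract}
Let $f$ be a newform with CM by $K$.  At odd inert primes of good
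reduction, Harron and Pottharst proved a cyclotomic Main Conjecture
for the finite-slope Selmer modules of the symmetric powers of $f$.
We prove such a Main Conjecture over the $\Z_p^2$-extension of $K$.
It holds at every prime that does not split in $K$, and for every
local condition of Panchishkin type.  The $p$-adic $L$-function is
constructed here; it is a tempered distribution in two variables that
interpolates all critical twists.  The cyclotomic theorem is recovered
by restriction.  The main tool is a comparison between the local
Iwasawa cohomology groups of two characters of opposite Hodge type.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $f$ be a newform with CM by an imaginary quadratic field $K$, and
let $p$ be an odd prime, inert in $K$ and prime to the level.  Harron
and Lei \cite{HL} attached admissible $p$-adic $L$-functions to the
symmetric powers of $f$.  Harron and Pottharst \cite{HP} showed that
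these functions generate the characteristic ideals of finite-slope
Selmer modules over the cyclotomic tower, provided $p$ is prime to the
order of the nebentypus.  The Main Conjectures \emph{without} $p$-adic
$L$-functions on which their proof rests are known more generally: for
elliptic units at every prime by Johnson-Leung and Kings \cite{JLK}
(see \cite{BB} for equivariant results), and for the zeta elements of
all CM forms, with $p$ inverted, by Burungale and Tian \cite{BT}.

The natural tower for a CM form has two variables.  At split primes
the Main Conjecture over this tower is Rubin's theorem \cite{Ru} on
the Katz $p$-adic $L$-function.  At nonsplit primes, $p$-adic
$L$-functions have been constructed on parts of the two-dimensional
character space: on the cyclotomic line \cite{HL,FL}, on the
anticyclotomic line \cite{BKO,BKNO}, on the curves where one
Hodge--Tate weight is fixed \cite{ST,KS}, and near highly ramified
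characters \cite{AI}.  The two-variable construction of Barrera
Salazar and Williams \cite{BW} excludes forms with CM by $K$, and also
inert primes with $a_p=0$.  The treatment of the CM case by Palacios
\cite{Pa} is for split primes.

In this paper we construct a $p$-adic $L$-function on the whole
character space and prove its Main Conjecture
(Theorems~\ref{t:main} and~\ref{t:sym}).  In the simplest case, that
of a CM elliptic curve over $\Q$ with Hecke character $\psi$ and a
good inert prime, the function has logarithmic growth and takes the
value
\[
L^{(p)}(\psi\nu,1)\,L^{(p)}(\psi\nu^{-1},1)/\Omega^2
\]
at every ray class character $\nu$ of $p$-power conductor.  Up to a
root number, the numerator is the twisted central value of the curve
over $K$.  The general theorem applies to any critical sum of Hecke
characters of $K$, and to any $(\varphi,\Gamma)$-submodule at $p$
satisfying Panchishkin's condition.  The prime may be $2$, may ramify
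in $K$, and may divide the level or the order of the nebentypus.  In
particular the theorem covers infinitely many symmetric powers of $f$
even when $f$ is supercuspidal at $p$.  In the setting of \cite{HP},
the restriction of our function to the cyclotomic line is a product of
two of the functions of \cite{HL}, and the theorem of \cite{HP}
follows (Corollary~\ref{c:cyc}).

As in \cite{HP}, all our identities of ideals have $p$ inverted.  From
an even symmetric power we omit the summand that is a Dirichlet
character; Remark~\ref{r:limits} shows that this cannot be avoided in
two variables.

The first section contains the global arguments.  Their inputs are the
theorem of \cite{JLK}, Kato's explicit reciprocity law, and one new
local result, Theorem~\ref{t:local}.  The second section proves this
local result and uses only notation from the first.  Its starting
point is that multiplying a class by Sen weights moves it into a
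smaller $(\varphi,\Gamma)$-module.  In the cyclotomic tower this idea
underlies the descriptions of Perrin-Riou's exponential by Berger
\cite{B1} and Nakamura \cite{Na2}.  We apply it at one embedding of
$K_p$ only, in order to pass from one Galois character to another.
The growth estimate adapts methods of Tate \cite{T} and Colmez
\cite{C}.

\section{Hecke characters and symmetric powers in two variables}

\subsection{Notations and hypotheses}\label{s:notation}

Fix embeddings $\overline\Q\subset\C$ and
$\overline\Q\subset\overline\Q_p\subset\B_\dR^+$, and normalize
$|p|=p^{-1}$.  Let $\chi$ be the cyclotomic character, let
$t\in\B_\dR$ be its period attached to $(e^{2\pi i/p^n})_n$, and put
$\B_e=\B_\cris^{\varphi=1}$.

Throughout, $K\subset\overline\Q$ is imaginary quadratic and $p$ is a
prime that does not split in $K$.  The completion $K_p$ has ring of
integers $\cO_p$ and absolute Galois group $G_p$.  The coefficient
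field $E\subset\overline\Q_p$ is a finite extension of $K_p$, which we
enlarge when necessary.  Let $\sigma\colon K_p\to E$ be the inclusion
and $\tau$ the other embedding.  Fontaine's functors are covariant,
and $\D_\dR=\D_{\dR,\sigma}\oplus\D_{\dR,\tau}$.  The
$(\varphi,\Gamma)$-module of a $G_p$-representation $V$ over the Robba
ring is written $\D(V)$.  A star denotes the Tate dual.

We identify a character $\eta$ with the line $E$ on which it acts, so
that $\eta^*=\eta^{-1}\chi$.  Its \emph{weights} are its Sen weights
$(a,b)$ at $(\sigma,\tau)$, those of $\chi$ being $(1,1)$.  A de Rham
character has \emph{type $\sigma$} if $a\le0<b$, and \emph{type
$\tau$} if $b\le0<a$.  Thus type $\rho$ means
$\Fil^0\D_\dR=\D_{\dR,\rho}$.  A character $\eta$ of $G_K$ is
\emph{algebraic} if it comes from an algebraic Hecke character.  In
that case $\eta_p$ denotes the component at $p$ of the Hecke
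character, a smooth character of $K_p^\times$.  We form $L(\eta,s)$
with geometric Frobenius elements, and write $L^{(p)}(\eta,s)$ when
the Euler factor at $p$ is removed.

Let $\cG$ be the Galois group over $K$ of the union of the ray class
fields of $p$-power conductor.  The reciprocity map
$\cO_p^\times\to\cG$ has finite kernel and open image.  Choose a
decomposition $\cG=\Delta\times\Z_p^2$ with $\Delta$ finite.  The
space $\fX$ of continuous characters of $\cG$ is then a finite union
of open unit bidiscs.  Put
\[
\Lambda=\cO_E[\![\cG]\!][1/p]\ \subset\ \cH=\cO(\fX).
\]
Let $\fX_n\subset\fX$ be the union of the closed bidiscs of radius
$p^{-1/p^n}$.  A function in $\cH$ has \emph{order $h$} if its
supremum on $\fX_n$ is $O(p^{nh})$.  The letter $A$ always stands for
one of the rings $\cO(\fX_n)$; it is regular of dimension two and flat
over $\Lambda$.  A subscript $A$ or $\Lambda$ indicates a twist by the
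universal character of $\cG$, and $\eta_A^*$ means $(\eta_A)^*$.  The
weights of the universal character are functions
$w_\sigma,w_\tau\in\cH$, and we abbreviate $w=w_\sigma$.

\subsection{Finite-slope Selmer complexes in two variables}

We call a finite direct sum $V$ of algebraic characters of $G_K$
\emph{critical} if each summand has type $\sigma$ or type $\tau$.  We
then write
\[
V=W\oplus W',\qquad W=\bigoplus_i\lambda_i,\qquad W'=\bigoplus_j\mu_j,
\]
where $\lambda_i$ has type $\sigma$ and weights $(a_i,b_i)$, and
$\mu_j$ has type $\tau$ and weights $(a'_j,b'_j)$.  A point
$\nu\in\fX$ is \emph{critical} if it is algebraic and twisting by it
preserves the type of each summand.  All points of finite order are
critical.

\begin{definition}
A \emph{refinement} of $V$ is a saturated
$(\varphi,\Gamma)$-submodule $D^+\subset\D(V)$ satisfying
Panchishkin's condition
$\D_\dR(V)=\D_\dR(D^+)\oplus\Fil^0\D_\dR(V)$.  We put
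$D^-=\D(V)/D^+$.
\end{definition}

\begin{lemma}\label{l:graph}
The refinements of $V$ are the intersections with $\D(V)$ of the
graphs of the isomorphisms $\phi\colon\D(W)[1/t]\to\D(W')[1/t]$.  The
map $(x,y)\mapsto\phi x-y$ identifies $D^-$ with $\phi\D(W)+\D(W')$.
Such isomorphisms $\phi$ correspond to the isomorphisms
$\bigoplus_i\lambda_{i,p}\cong\bigoplus_j\mu_{j,p}$ of representations
of $K_p^\times$.
\end{lemma}

\begin{proof}
We have
$\Fil^0\D_\dR(V)=\D_{\dR,\sigma}(W)\oplus\D_{\dR,\tau}(W')$.  So
Panchishkin's condition says that $D^+\to\D(W')$ is bijective on
$\D_{\dR,\sigma}$ and that $D^+\to\D(W)$ is bijective on
$\D_{\dR,\tau}$.  For a de Rham $(\varphi,\Gamma)$-module, each
component of $\D_\dR$ has dimension equal to the rank.  The condition
therefore says that both projections are injections between modules of
equal rank, that is, isomorphisms after inverting $t$.  This gives the
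first two assertions.

The morphisms $\D(\lambda_i)[1/t]\to\D(\mu_j)[1/t]$ form the space
$\D_\cris(\mu_j/\lambda_i)^{\varphi=1}$.  This is a line if
$\lambda_{i,p}=\mu_{j,p}$ and zero otherwise, which gives the last
assertion.
\end{proof}

Fix a refinement, and put $r=\dim W=\dim W'$.  For an algebraic
character $\eta$, let $\RG(K,\eta_A)$ be the continuous cochain
complex of $G_{K,S}$ with coefficients in $\eta_A$, where $S$ consists
of the prime above $p$ and the primes at which $\eta$ ramifies.  At
the primes of $S$ not above $p$ the local cohomology of $\eta_A$
vanishes, because inertia acts by a nontrivial character of finite
order.  So the unramified local conditions of \cite{HP} away from $p$
are already imposed.  We extend the notation additively to $V$, and
define the Selmer complex by
\[
\RGt(V_A,D^+)=\Fib\bigl(\RG(K,V_A)\to\RG(K_p,D^-_A)\bigr).
\]

By \cite[\S\S1--2]{Po} and \cite[\S4.4]{KPX}, the complexes on the
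right are perfect with cohomology in degrees $[0,2]$, and they commute
with derived base change.  Moreover Galois cohomology over $A$ is the
base change of Galois cohomology over $\Lambda$, and local Galois
cohomology agrees with the cohomology of $(\varphi,\Gamma)$-modules.
Hence the groups $H^2(\RGt(V_A,D^+))$ form a coherent sheaf on $\fX$,
or equivalently a coadmissible $\cH$-module, which we denote by
$\Ht^2_\Iw(K,V,D^+)$.  We call it \emph{torsion} if its support
contains no component of $\fX$.  In that case its lengths at the
primes of height one define a divisor, and its \emph{characteristic
ideal} consists of the functions vanishing on this divisor.

Let $\Sigma\subset\fX$ be the finite set of points $\nu$ such that
some summand of $V\otimes\nu$ restricts on $G_p$ to $1$ or to $\chi$.
If $\nu\notin\Sigma$, then $H^0(K,V\otimes\nu)=0$.  Also
$H^2(K_p,V\otimes\nu)$ vanishes, and so does its quotient
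$H^2(K_p,D^-\otimes\nu)$.  The fiber of the Selmer complex at $\nu$
thus has cohomology only in degrees $1$ and $2$.  Consequently,
locally on $\fX\setminus\Sigma$,
\begin{equation}\label{e:twoterm}
\RGt(V_A,D^+)\simeq[\cO^{d_1}\to\cO^{d_2}]
\qquad\text{in degrees }1,2.
\end{equation}

\subsection{Elliptic units}

Let $\eta$ be algebraic, with prime-to-$p$ conductor $\mathfrak f$.
For a nontrivial ideal $\fa$ prime to $6p\mathfrak f$, twist the
norm-compatible elliptic units ${}_\fa z_{p^\infty\mathfrak f}$ of
\cite[\S15.5]{K2} by $\eta\chi^{-1}$.  This gives a class
${}_\fa z_\eta\in H^1(K,\eta_\Lambda)$.  Let $\sigma_\fa$ be the Artin
symbol.  The operator $\mathrm N\fa-\sigma_\fa$ becomes multiplication
by the non-zero-divisor $c_\fa\in\Lambda$ given by
$c_\fa(\nu)=\mathrm N\fa\,(1-(\eta\nu)(\sigma_\fa)^{-1})$.  The class
\[
z_\eta=c_\fa^{-1}\cdot{}_\fa z_\eta
\]
does not depend on $\fa$.  It is therefore regular at every point
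$\nu$ with $\eta\nu\ne1$, and in particular at every prime of height
one.  Its value at $\nu$ depends only on $\eta\nu$; we call it
$z(\eta\nu)\in H^1(K,\eta\nu)$.

\begin{theorem}[Rubin, Johnson-Leung--Kings]\label{t:JLK}
One has $H^0(K,\eta_\Lambda)=0$.  Over the localization of $\Lambda$
at any prime of height one, $H^1(K,\eta_\Lambda)$ is free of rank one,
and $H^1(K,\eta_\Lambda)/\Lambda z_\eta$ and $H^2(K,\eta_\Lambda)$
have the same finite length.
\end{theorem}

This is \cite[Theorem~5.2]{JLK}, which holds for all $p$; see also
\cite[Theorem~2.1]{BT}.  It applies because, on each component of
$\fX$, the character $\eta_\Lambda$ is the product of a character of
finite order and a translate of the universal character of the
$\Z_p^2$-extension.

Choose an elliptic curve over $\overline\Q$ with CM by $\cO_K$, a
nonzero invariant differential on it, and a nonzero rational homology
class.  Let $\Omega\in\C^\times$ and $\Omega_p\in\B_\dR^\times$ be the
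resulting periods.  For $\eta$ of weights $(a,b)$ put
\[
\Omega(\eta)=\Omega^{b-a}(2\pi i)^{1-b},\qquad
\Omega_p(\eta)=\Omega_p^{b-a}t^{-b}.
\]
Let $\pi\colon\B_\dR\otimes_{\Q_p}\overline\Q_p\to\B_\dR$ be
multiplication.

\begin{theorem}[Kato, Rohrlich]\label{t:kato}
Let $\eta$ be algebraic of type $\sigma$.
\begin{enumerate}
\item The number $L^{(p)}(\eta^*,0)/\Omega(\eta)$ is algebraic, and
\[
\pi\bigl(\exp^*z(\eta)\bigr)
=\frac{L^{(p)}(\eta^*,0)}{\Omega(\eta)}\,\Omega_p(\eta).
\]
\item One has $L^{(p)}((\eta\theta)^*,0)\ne0$ for all but finitely
many finite-order characters $\theta$ of $\Gal(K(\mu_{p^\infty})/K)$.
\end{enumerate}
\end{theorem}

For $b=1$, part (1) is \cite[Proposition~15.9]{K2}.  In general it is
\cite[Theorem~12.5(1)]{K2} combined with \cite[(15.16.1)]{K2}, applied
to the CM newform of weight $b-a+1$ attached to $\eta\chi^{-b}$.  Part
(2) follows from \cite[Theorem~13.5]{K2} and the functional equation
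of that newform.

\subsection{The Main Conjecture for sums of Hecke characters}

\begin{theorem}\label{t:main}
Let $p$ be any prime that does not split in $K$, let $V$ be a critical
sum of algebraic characters of $G_K$, and let $D^+$ be any refinement
of $V$.  Then $\Ht^2_\Iw(K,V,D^+)$ is torsion, and there is a unique
$\sL=\sL_{V,D^+}\in\cH$ with the following two properties.
\begin{enumerate}
\item At every critical $\nu\in\fX$, with $s=w(\nu)$,
\[
\sL(\nu)=\prod_{i=1}^r(-1)^{a_i+s}(-a_i-s)!\,(a'_i+s-1)!\,
\frac{L^{(p)}((\lambda_i\nu)^*,0)\,L^{(p)}(\mu_i\nu,0)}
     {\Omega(\lambda_i)\,\Omega(\mu_i^*)}.
\]
\item $\chr_\cH\Ht^2_\Iw(K,V,D^+)=(\sL)$.
\end{enumerate}
This function has order $\sum_i(a'_i-a_i)$.
\end{theorem}

The functional equation exchanges $L((\lambda_i\nu)^*,0)$ with
$L(\lambda_i\nu,0)$.  So (1) is an interpolation of the values
$L(V\otimes\nu,0)$, written in a form that needs no $\epsilon$-factors.

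\begin{proof}
\emph{Construction.}  Let $\phi$ be the isomorphism attached to $D^+$
by Lemma~\ref{l:graph}.  Its components
$\phi_{ij}\colon\D(\lambda_i)[1/t]\to\D(\mu_j)[1/t]$ are given by
elements $\beta_{ij}\in\B_e\otimes E$, and the matrix $(\beta_{ij})$
is invertible.  Put
\[
P_{ij}(X)=\prod_{l=a_i}^{a'_j-1}(X+l).
\]
If $\phi_{ij}\ne0$, then Theorem~\ref{t:local} below attaches to it a
map
\[
\Psi_{ij}\colon H^1(K_p,\lambda_{i,A})\to H^1(K_p,\mu_{j,A}).
\]
If $\phi_{ij}=0$, put $\Psi_{ij}=0$.  Let $z_i=z_{\lambda_i}$.  Let
$z'_j$ be the pullback of $z_{\mu_j^*}$ under $\nu\mapsto\nu^{-1}$,
which is a class for $\mu_{j,\Lambda}^*$.  Using the local Tate
pairing, define
\[
\sL_{ij}=\langle\Psi_{ij}z_i,z'_j\rangle,\qquad
\sL_0=\det(\sL_{ij}).
\]
The $\sL_{ij}$ are regular at all primes of height one of each $A$.
Since $A$ is normal, they belong to $\cH$.

\emph{Interpolation.}  Let $\nu$ be critical and $s=w(\nu)$.  If $d$
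and $d'$ lie in the $\sigma$-components of $\D_\dR(\mu_j\nu)$ and
$\D_\dR((\mu_j\nu)^*)$, then their de Rham pairing is
$t\,\pi(d)\pi(d')$.  So Theorem~\ref{t:local}(2) gives
\[
\sL_{ij}(\nu)=\pm t\,\pi(\beta_{ij})\,P'_{ij}(s)\,
\pi\bigl(\exp^*z(\lambda_i\nu)\bigr)\,
\pi\bigl(\exp^*z((\mu_j\nu)^*)\bigr),
\]
with a universal sign.  Here
\[
P'_{ij}(s)=(-1)^{a_i+s}(-a_i-s)!\cdot(a'_j+s-1)!.
\]
Apart from $\pi(\beta_{ij})$, every factor depends on $i$ alone or on
$j$ alone, so it can be taken out of the determinant.  Both
$\lambda_i\nu$ and $(\mu_j\nu)^*$ have type $\sigma$, so
Theorem~\ref{t:kato}(1) applies to them.  The product
$\Omega(\lambda_i\nu)\Omega((\mu_i\nu)^*)$ does not depend on $\nu$,
and neither does its $p$-adic analogue.  Thus $\sL_0(\nu)$ equals the
right side of (1) multiplied by the constant
\[
c=(\pm t)^r\det\bigl(\pi(\beta_{ij})\bigr)
\prod_i\Omega_p(\lambda_i)\Omega_p(\mu_i^*)\in\B_\dR^\times.
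\]
By Theorem~\ref{t:kato}(2), every component of $\fX$ contains a point
of finite order at which the right side of (1) is nonzero.  It follows
that $c\in\overline\Q_p^\times$ and that $\sL_0$ vanishes identically
on no component.  We put $\sL=c^{-1}\sL_0$, which satisfies (1).

\emph{Growth.}  The classes $z_i$ and $z'_j$ have denominators in
$\Lambda$.  By Theorem~\ref{t:local}(3), there is a non-zero-divisor
$g\in\Lambda$ such that $g\sL_{ij}$ has order $a'_j-a_i$.  On each
component of $\fX_n$ the supremum norm is multiplicative, and the norm
of $g$ is nonzero and nondecreasing in $n$.  Hence $\sL_{ij}$ has
order $a'_j-a_i$, and $\sL$ has the asserted order.

\emph{The characteristic ideal.}  Let $R$ be the localization of $A$
at a prime of height one, with valuation $v$ and fraction field $Q$.
In this step all complexes are localized to $R$.  Suppose that $X$ is
a perfect complex such that $X\otimes Q$ has cohomology only in degree
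one, and let $\mathbf b$ be a basis of $H^1(X)\otimes Q$.  Put
\[
I(X,\mathbf b)=\sum_q(-1)^q\length H^q(X)_{\mathrm{tors}}
-v(\det\mathbf b),
\]
where the determinant is taken relative to a basis of $H^1(X)$ modulo
torsion.  We use two standard rules.  If $X\to Y$ has a fiber $F$ with
torsion cohomology, then $I(X,\mathbf b)=I(Y,\mathbf b)+I(F)$.  If
$\mathbf b^\vee$ is the dual basis, then
$I(\mathbf R\!\Hom(X,R)[-2],\mathbf b^\vee)=-I(X,\mathbf b)$.

Write $\mathbf z=(z_i)$ and $\mathbf z'=(z'_j)$.  By
Theorem~\ref{t:JLK} and flat base change,
\[
I(\RG(K,W_A),\mathbf z)=0,\qquad I(\RG(K,W'^*_A),\mathbf z')=0.
\]
Identify $D^-$ with $N=\phi\D(W)+\D(W')$, and consider
\[
Y_0=\Cone\bigl(\RG(K,W'_A)\to\RG(K_p,W'_A)\bigr),\qquad
Y=\Cone\bigl(\RG(K,W'_A)\to\RG(K_p,N_A)\bigr).
\]
Poitou--Tate duality \cite[\S5.4]{Ne} identifies $Y_0$ with
$\mathbf R\!\Hom(\RG(K,W'^*_A),R)[-2]$, and under this identification
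the map $H^1(K_p,W'_A)\to H^1(Y_0)$ is given by the local Tate
pairing.  This holds for $p=2$ as well, since $K$ has no real place.
Therefore $I(Y_0,\mathbf z'^\vee)=0$.

The filtration of $N$ is that of $W$ at $\sigma$ and that of $W'$ at
$\tau$.  By Lemma~\ref{l:modify}, the fiber of $Y_0\to Y$ has
cohomology only in degree two, of length $v(\prod_iP_{ii}(w))$.  Thus
\[
I(Y,\mathbf z'^\vee)=-v\Bigl(\prod_iP_{ii}(w)\Bigr).
\]
The same lemma shows that, over $Q$, the cohomology of $N_A$ and the
maps $\Psi_{ij}$ may all be computed in the cohomology of
$t^{-l}\D(W')_A$ for one large $l$.  So the image of $z_i$ in
$H^1(Y)\otimes Q$ has coordinates $\sL_{ij}/P_{ij}(w)$ in the basis
$\mathbf z'^\vee$, up to a common sign.  Now $P_{ij}$ is the product
of a polynomial depending on $i$ (the factors with $l\le0$) and a
polynomial depending on $j$.  Hence
\[
\det\bigl(\sL_{ij}/P_{ij}(w)\bigr)
=\sL_0\Big/\prod_iP_{ii}(w)\ne0.
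\]
It follows that $\mathbf z$ maps to a basis of $H^1(Y)\otimes Q$, and
that $I(Y,\mathbf z)=-v(\sL_0)$.

The Selmer complex is the fiber of $\RG(K,W_A)\to Y$.  So its
cohomology is torsion, and
\[
I\bigl(\RGt(V_A,D^+)\bigr)
=I(\RG(K,W_A),\mathbf z)-I(Y,\mathbf z)=v(\sL).
\]
By \eqref{e:twoterm}, the left side is the length of $\Ht^2_\Iw$ over
$R$.  This proves that the module is torsion, and proves (2).

\emph{Uniqueness.}  Any other function satisfying (1) and (2) has the
form $u\sL$ with $u\in\cH^\times$.  A unit has constant absolute value
on each component, so $u\in\Lambda$.  Let $\nu$ have finite order.  By
(1) and Theorem~\ref{t:kato}(2), we have $u(\nu\theta)=1$ for almost
all finite-order characters $\theta$ of the cyclotomic
$\Z_p$-extension.  Weierstrass preparation then gives $u(\nu)=1$.  An
element of $\Lambda$ is determined by its values at the points of
finite order, so $u=1$.
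\end{proof}

\begin{corollary}\label{c:special}
Let $\fY\subset\fX\setminus\Sigma$ be a smooth connected curve, for
example the part outside $\Sigma$ of the character disc of any
$\Z_p$-extension of $K$.  The Selmer module formed over $\fY$ is
torsion if and only if $\sL|_\fY\ne0$, and in that case its divisor is
the divisor of $\sL|_\fY$.  At each point $\nu\notin\Sigma$, the
Selmer complex of $V\otimes\nu$ is acyclic if and only if
$\sL(\nu)\ne0$.
\end{corollary}

\begin{proof}
By the proof of the theorem, $d_1=d_2$ in \eqref{e:twoterm}, and the
determinant of the differential is $\sL$ times a unit.  Now restrict
\eqref{e:twoterm} to $\fY$ or to $\nu$.
\end{proof}

\subsection{The Main Conjecture for symmetric powers}

Let $f$ be a newform of weight $k\ge2$ and level $N_f$ with CM by $K$.
As in \cite{HP}, let $V_f$ be the dual of Deligne's representation and
put $V_m=\Sym^mV_f\otimes(\det V_f)^{-\lfloor m/2\rfloor}$.  Write
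$V_f|_{G_K}=\psi\oplus\psi^c$, where $\psi$ has weights $(0,k-1)$.
For $m\ge1$ put $r=\lceil m/2\rceil$ and
\[
\lambda_i=\psi^{m-i}(\psi^c)^i(\det V_f)^{-\lfloor m/2\rfloor},
\qquad \mu_i=\lambda_i^c\qquad(0\le i<r).
\]
Each $\lambda_i$ has type $\sigma$.  The critical sum
$V_m^\circ=\bigoplus_i(\lambda_i\oplus\mu_i)$ is all of $V_m|_{G_K}$
if $m$ is odd.  If $m$ is even, it is the complement of the summand
that is a Dirichlet character.  The smooth character $\psi_p/\psi^c_p$
is trivial on $\Q_p^\times$, so it has some finite order $d$.  If
$p\nmid N_f$, then $p$ is inert and $d=1$.

\begin{theorem}\label{t:sym}
Let $p$ be any prime that does not split in $K$.  Then $V_m^\circ$ has
a refinement if and only if $d$ divides $\lceil m/2\rceil$ or
$\lfloor m/2\rfloor+1$.  If $p\nmid N_f$, refinements exist for all
$m$ and are parametrized by $\GL_r(E)$.  For every refinement $D^+$,
the module $\Ht^2_\Iw(K,V_m^\circ,D^+)$ is torsion and
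\[
\chr_\cH\Ht^2_\Iw(K,V_m^\circ,D^+)=(\sL_{V_m^\circ,D^+}).
\]
The function $\sL_{V_m^\circ,D^+}$ has order
$(k-1)\lfloor(m+1)^2/4\rfloor$.
\end{theorem}

\begin{proof}
Put $r'=m+1-r$.  By Lemma~\ref{l:graph}, a refinement exists exactly
when the multiset $\{0,\dots,r-1\}$ in $\Z/d$ is invariant under
translation by $r'$.  Taking Fourier transforms, this means that
$(1-\zeta^r)(1-\zeta^{r'})=0$ for all $\zeta$ with $\zeta^d=1$, which
means that $d\mid r$ or $d\mid r'$.  If $d=1$, then every invertible
matrix defines an isomorphism $\phi$.  The remaining assertions are
Theorem~\ref{t:main}, since $a'_i-a_i=(m-2i)(k-1)$.
\end{proof}

For the comparison with \cite{HP}, suppose that $p$ is odd and
$p\nmid N_f$.  The space $\fY$ of characters of
$\Gal(\Q(\mu_{p^\infty})/\Q)$ is a closed subspace of $\fX$.  It
misses $\Sigma$, because $w_\sigma=w_\tau$ on $\fY$.  The
representation of $G_\Q$ induced from $\lambda_i$ is a Tate twist of
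$V_{f_i}$, for a CM newform $f_i$ of level prime to $p$.  The Hecke
polynomial of $f_i$ at $p$ has roots $\pm\alpha_i$.

A choice $\ft$ of one root for each $i$ determines a rank-one
submodule over $\Q_p$ in each of these induced representations.  Over
$K_p$ such a submodule projects nontrivially to both $\D(\lambda_i)$
and $\D(\mu_i)$, since $\Gal(K_p/\Q_p)$ exchanges the two summands.
So $\ft$ gives a refinement $D_\ft^+$, for which $\phi$ is diagonal.

Let $X_\ft$ be the cyclotomic Selmer module of \cite{HP} and $L_\ft$
the admissible $p$-adic $L$-function, both without the Dirichlet
factor.  We choose the variable so that, at $\theta\in\fY$, both refer
to the twist by $\theta$.  This absorbs the operators $\iota$ and
$\mathrm{Tw}$ appearing in \cite{HP}.

\begin{corollary}\label{c:cyc}
Let $p$ be odd and inert, with $p\nmid N_f$.  The restriction to $\fY$
of $\Ht^2_\Iw(K,V_m^\circ,D^+_\ft)$ is $X_\ft\oplus X_{-\ft}$.  On
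each component of $\fY$, the function $\sL_{V_m^\circ,D^+_\ft}$ is the
product of $L_\ft L_{-\ft}$, a nonzero constant and a group element.
Moreover $\chr X_\ft=(L_\ft)$, with no hypothesis on the nebentypus.
\end{corollary}

Together with the theorem of Mazur and Wiles for the Dirichlet factor,
the last identity is the Main Conjecture of \cite{HP}.  That identity
can also be obtained by inserting \cite{BT} into the proof given in
\cite{HP}.

\begin{proof}
All the objects decompose over $i$.  So we may consider one
representation $V_g(-j)$, where $g$ has weight $k'$, level $M$,
nebentypus $\epsilon$ and roots $\pm\alpha$, and $0\le j\le k'-2$.
Twisting by the quadratic character of $K$ preserves $V_g$ and
exchanges the submodules attached to $\alpha$ and $-\alpha$.  By
Shapiro's lemma, the Selmer complex over $K$ restricts on $\fY$ to the
sum of the two Selmer complexes over $\Q$.  With \eqref{e:twoterm}
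this gives the first assertion, and Corollary~\ref{c:special} gives
\[
(\sL|_\fY)=\chr X_\alpha\cdot\chr X_{-\alpha}.
\]

The computation in the proof of \cite[Theorem~7.1]{HP}, used with only
Kato's divisibility \cite[Theorem~12.5(3)]{K2}, shows that
$(L_{\pm\alpha})=u\cdot\chr X_{\pm\alpha}$ for a bounded function $u$.
Here $u$ generates the quotient of the two characteristic ideals in
that divisibility.  Hence $L_\alpha L_{-\alpha}=u^2u'\sL|_\fY$ for
some unit $u'$.

Let $\theta$ have conductor $p^n$ with $n$ large.  Let $\vartheta$ be
the Dirichlet character for which
$L((V_g(-j)\otimes\theta)^*,0)=L(g,\vartheta,j+1)$, and let
$G(\vartheta)$ be its Gauss sum.  Write $\sim$ for equality up to a
nonzero constant depending only on $\theta(-1)$.  The interpolation
formula for $L_{\pm\alpha}$ and the functional equation read
\begin{align*}
L_{\pm\alpha}(\theta)&\sim
(\pm\alpha)^{-n}p^{n(j+1)}G(\vartheta)^{-1}L(g,\vartheta,j+1),\\
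L(g,\vartheta,j+1)&\sim
\epsilon(p)^n\vartheta(M)G(\vartheta)^2p^{n(k'-2j-3)}
L(\bar g,\bar\vartheta,k'-1-j).
\end{align*}
Since $-\alpha^2=\epsilon(p)p^{k'-1}$, comparison with
Theorem~\ref{t:main}(1) gives
$L_\alpha L_{-\alpha}(\theta)\sim\vartheta(M)\sL(\theta)$.  The right
side is nonzero for almost all $\theta$.  So on each component the
bounded function $u^2u'$ is a nonzero constant times a group element.
In particular $u$ is a unit.
\end{proof}

\begin{remark}
Nondiagonal refinements occur naturally.  Let $p\nmid N_f$ and
$m=2r-1$, and let $D_\alpha\subset\D(V_f)$ be the submodule attached
to a root $\alpha$.  Then $D_\alpha^r\cdot\Sym^{r-1}\D(V_f)$, suitably
twisted, is a refinement of $V_m$.  Indeed, no nonzero binary form of
degree $2r-1$ is divisible by $(x+y)^rx^r$ or by $(x+y)^ry^r$.  For
$m\ge3$ this refinement is not diagonal, because $(x+y)^2$ divides no
nonzero binomial.  It is therefore not among those treated in
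\cite{HP}.
\end{remark}

\begin{remark}\label{r:limits}
(1) For any $(\varphi,\Gamma)$-submodule $D^+$, the Selmer complex has
generic Euler characteristic $2\rank D^--\dim V$.  If $m$ is even,
this is odd for $V=V_m|_{G_K}$.  So no finite-slope Selmer complex of
the whole of $V_m$ has torsion cohomology over $\fX$.

(2) The Hecke characters must be taken in pairs, for a reason that
goes back to Greenberg \cite{G}.  Let $\psi$ come from an elliptic
curve over $\Q$, and let $p\ge5$ be a good inert prime.  The
anticyclotomic disc contains an accumulating set of algebraic $\nu$
for which $\psi\nu$ has the same type as $\psi$ and has root number
$-1$.  A function in $\cH$ vanishing at these points vanishes on the
whole disc.  But $L(\psi\nu,1)\ne0$ for infinitely many $\nu$ of
finite order in that disc \cite{Ro}.  So no function in $\cH$
interpolates, with nonzero factors, all the critical twists of $\psi$
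alone.

(3) The growth of $\sL$ is critical.  For $r=1$, the function
$P_{11}(w)$ has the order stated in Theorem~\ref{t:main} and vanishes
at all critical points.  So growth and interpolation alone do not
determine $\sL$.  This is why Corollary~\ref{c:cyc} does not follow
just from comparing values.
\end{remark}

\section{Local Iwasawa cohomology for characters of opposite type}

This section is local, and keeps the notation of \S\ref{s:notation}.
We use Berger's exact equivalence \cite{B2} between
$(\varphi,\Gamma)$-modules $D$ and $B$-pairs $(W_e(D),W_\dR^+(D))$.
The $\B_e$-representation $W_e(D)$ depends only on $D[1/t]$, and
$W_e(\D(V))=\B_e\otimes V$.  By \cite[Appendix]{Na1}, the cohomology
of $D$ is functorially that of the complex of $G_p$-modules
\[
W_e(D)\oplus W_\dR^+(D)\to W_\dR^+(D)[1/t].
\]
In particular there is a functorial map
$H^1(K_p,D)\to H^1(G_p,W_e(D))$.  If $D$ is de Rham, then $W_\dR^+(D)$
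is the lattice spanned by the spaces $t^{-n}\Fil^n\D_\dR(D)$.

\begin{lemma}\label{l:modify}
Let $D_1\subset D_2$ be de Rham $(\varphi,\Gamma)$-modules of the same
rank.  The cone of $\RG(K_p,D_{1,A})\to\RG(K_p,D_{2,A})$ has
cohomology only in degree one.  This cohomology is an iterated
extension of invertible $A/(w_\rho-n)$-modules, in which the pair
$(\rho,n)\in\{\sigma,\tau\}\times\Z$ occurs
\[
\dim_E\Fil^n\D_{\dR,\rho}(D_2)-\dim_E\Fil^n\D_{\dR,\rho}(D_1)
\]
times.
\end{lemma}

\begin{proof}
Suppose the filtrations differ at $\rho$, and let $n$ be the smallest
index at which they differ.  Adjoining to $\Fil^n\D_{\dR,\rho}(D_1)$
one new vector of $\Fil^n\D_{\dR,\rho}(D_2)$ gives another filtration,
and hence a module between $D_1$ and $D_2$.  By induction we may
assume that this module is $D_2$.  Then
\[
W_\dR^+(D_2)/W_\dR^+(D_1)\cong\C_p(-n)\otimes_{K_p,\rho}E.
\]

Let $C$ be the cone, which is perfect, and let $B$ be an Artinian
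quotient of $A$.  By base change and the comparison with $B$-pairs,
the group $H^q(C\otimes_A^{\mathbf L}B)$ has the same $E$-dimension as
$H^q(G_p,\C_p(-n)\otimes_{K_p,\rho}B)$, where $G_p$ acts on $B$ by the
universal character.  The Sen operator of this $\C_p$-representation
is multiplication by $w_\rho-n$.  By Sen's theory \cite{S}, the
dimension is $\dim_EB/(w_\rho-n)$ for $q=0,1$, and is zero for all
other $q$.

First take $B$ to be a field.  We see that $C$ is acyclic near any
point where $w_\rho\ne n$.  Near any other point, with local ring
$(\cO,\mathfrak m)$, it has the form $[\cO\xrightarrow{g}\cO]$ in
degrees $0,1$.  Then $\dim B/(g)=\dim B/(w_\rho-n)$ for all Artinian
quotients $B$ of $\cO$.  Taking $B=\cO/(\mathfrak m^l,g)$ and
$B=\cO/(\mathfrak m^l,w_\rho-n)$ for all $l$ shows that
$(g)=(w_\rho-n)$.
\end{proof}

Now let $\lambda$ and $\mu$ be de Rham characters of $G_p$, of types
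$\sigma$ and $\tau$, with weights $(a,b)$ and $(a',b')$.  Suppose
given an isomorphism $\phi\colon\D(\lambda)[1/t]\to\D(\mu)[1/t]$.  Put
\[
N=\phi\D(\lambda)+\D(\mu),\qquad h=a'-a,\qquad
P(X)=\prod_{l=a}^{a'-1}(X+l).
\]
We also write $\phi$ for the induced maps on $\B_e$-representations
and on $\D_\dR$, and for their twists.  The brackets
$\langle\ ,\ \rangle$ denote the Tate pairing.  The brackets $[\ ,\ ]$
denote the de Rham pairing, which includes the trace from $K_p$ to
$\Q_p$.

\begin{theorem}\label{t:local}\leavevmode
\begin{enumerate}
\item There is a unique $A$-linear map
$\Psi\colon H^1(K_p,\lambda_A)\to H^1(K_p,\mu_A)$ such that
$\Psi x=P(w)\,\phi x$ in $H^1(K_p,N_A)$.  These maps are compatible as
$A$ varies.
\item Let $\nu$ be a point at which $\lambda\nu$ and $\mu\nu$ are de
Rham, of types $\sigma$ and $\tau$.  For $x\in H^1(K_p,\lambda_A)$ and
$y\in H^1(K_p,\mu_A^*)$ one has
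\[
\langle\Psi x,y\rangle(\nu)
=\pm P'(w(\nu))\,[\phi\exp^*x_\nu,\ \exp^*y_\nu].
\]
The sign depends only on the convention for the Tate pairing.
\item If $x\in H^1(K_p,\lambda_\Lambda)$ and
$y\in H^1(K_p,\mu_\Lambda^*)$, then $\langle\Psi x,y\rangle\in\cH$ has
order $h$.
\end{enumerate}
\end{theorem}

We prove the three parts in order.  The filtrations of $\D(\mu)$ and
$N$ agree at $\tau$.  At $\sigma$ they differ by one dimension for
each $n$ with $-a'<n\le-a$.  By Lemma~\ref{l:modify}, the map
$H^1(K_p,\mu_A)\to H^1(K_p,N_A)$ is injective, and $P(w)$ kills its
cokernel.  This proves (1).

For (2) we use the following facts about a de Rham representation $U$
\cite[II, Proposition~1.2.3 and Theorem~1.4.1]{K1}.  Multiplication by
the cocycle $\log\chi$ gives isomorphisms
\[
\D_\dR(U)\cong H^1(G_p,\B_\dR\otimes U),\qquad
\Fil^0\D_\dR(U)\cong H^1(G_p,\B_\dR^+\otimes U).
\]
It therefore embeds $\D_\dR(U)/\Fil^0$ in
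$H^1(G_p,(\B_\dR/\B_\dR^+)\otimes U)$.  The image of a class
$x\in H^1(K_p,U)$ in $H^1(G_p,\B_\dR\otimes U)$ is
$\log\chi\cdot\exp^*x$.  Finally,
$\langle\exp\delta,y\rangle=\pm[\delta,\exp^*y]$.

Specialize the identity of (1) at the first-order deformation
$\nu_\varepsilon=\nu\cdot(1+\varepsilon\log\chi)$, where
$\varepsilon^2=0$.  We have $w(\nu_\varepsilon)=w(\nu)+\varepsilon$,
and $P(w(\nu))=0$ by the assumption on the types.  So $P(w)$
specializes to $\varepsilon c$, where $c=P'(w(\nu))$.  Represent the
specialization of $\Psi x$ by a cocycle $\xi_0+\varepsilon\xi_1$, and
$x_\nu$ by a cocycle $\xi$.  Passing to $W_e$, we find
$n_0,n_1\in\B_e\otimes\mu\nu$ such that
$\xi_0+\varepsilon\xi_1-\varepsilon c\,\phi\xi$ is the coboundary of
$n_0+\varepsilon n_1$.  Explicitly, for $g\in G_p$,
\begin{align*}
\xi_0(g)&=(g-1)n_0,\\
\xi_1(g)-c\,\phi\xi(g)&=(g-1)n_1+\log\chi(g)\,gn_0.
\end{align*}

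Reduce both equations modulo $\B_\dR^+\otimes\mu\nu$, which contains
the values of $\xi_0$ and $\xi_1$.  The first equation shows that the
image $\delta$ of $n_0$ is $G_p$-invariant, so that
$\delta\in\D_\dR(\mu\nu)/\Fil^0$.  By the definition of the
Bloch--Kato exponential, $(\Psi x)_\nu=\exp\delta$.  The second
equation shows that $\log\chi\cdot(\delta+c\,\phi\exp^*x_\nu)$ is a
coboundary in $(\B_\dR/\B_\dR^+)\otimes\mu\nu$.  Hence
$\delta\equiv-c\,\phi\exp^*x_\nu$ modulo $\Fil^0$, and
\[
(\Psi x)_\nu=-P'(w(\nu))\,\exp(\phi\exp^*x_\nu).
\]
Pairing with $y_\nu$ proves (2).

Part (3) needs a version of Tate's estimates whose constants are
uniform in the tower.  For large $n$, the reciprocity map identifies
$1+p^n\cO_p$ with an open subgroup of the inertia subgroup of $\cG$.
Let $K_n$ be the finite abelian extension of $K_p$ whose absolute
Galois group is the preimage of this subgroup in $G_p$.

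\begin{lemma}\label{l:tate}
Let $n$ be as above, with $n\ge2$.  Let $\eta\in\fX$ take values in
the ring of integers $\cO'$ of a finite extension of $E$, and suppose
that $\eta\equiv1\pmod{p^{17}}$ on $G_{K_n}$.  Put
$S=\cO_{\C_p}\otimes_{\cO_p,\sigma}\cO'$.  Then $p^{n+12}w(\eta)$ lies
in $\cO'$ and kills $H^1(K_n,S(\eta))$.
\end{lemma}

\begin{proof}
Write $L=K_n$.  Let $L_\infty=\bigcup_lL_l$ be its cyclotomic
$\Z_p$-extension, and let $\gamma$ be a topological generator of
$\Gal(L_\infty/L)$.  This extension is totally ramified, and
$\log\chi$ identifies its Galois group with
$\Tr_{K_p/\Q_p}(p^n\cO_p)$.  In particular $\log\chi(\gamma)$ divides
$p^{n+1}$.

\emph{Step 1: the differents.}  Let $\mathfrak p$ be the maximal ideal
of $\cO_p$, with $p\cO_p=\mathfrak p^e$.  Let $g_{l,i}$ be the
reciprocal of the order of the image in $\Gal(L_l/K_p)$ of the $i$-th
unit group of $K_p$.  By the conductor--discriminant formula, the
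different of $L_l/K_p$ has $p$-adic valuation
$e^{-1}\sum_{i\ge0}(1-g_{l,i})$.  So the different of $L_{l+1}/L_l$
has valuation
\[
d_l=e^{-1}\sum_{i\ge0}(g_{l,i}-g_{l+1,i}),
\]
and every term of this sum is nonnegative.

For $i\ge en$, the $i$-th unit group has image $\Tr(\mathfrak p^i)$ in
$\Gal(L_\infty/L)$.  Since
$\Tr(\mathfrak p^{i+e})=p\Tr(\mathfrak p^i)$, we get
$g_{l,i}=g_{l+1,i+e}$ for such $i$.  We also get $g_{l+1,i}\le p^{-l}$
for $en\le i<en+e$, and $g_{l+1,i}=1$ for large $i$.  The part of the
sum with $i\ge en$ therefore telescopes, and gives $d_l\ge1-p^{-l}$.
A uniformizer of $L_l$ has valuation at most $p^{-l}$, so
\[
|p^{-1}\Tr_{L_{l+1}/L_l}y|\le p^{2/p^l}|y|\qquad(y\in L_{l+1}).
\]

\emph{Step 2: the normalized trace.}  Let $T\colon L_\infty\to L$ be
the normalized trace.  For $y\in L_{l+1}$ put
$y'=p^{-1}\Tr_{L_{l+1}/L_l}y$.  Then
\[
|y-y'|\le p\,|\gamma y-y|,\qquad
|\gamma y'-y'|\le p^{2/p^l}|\gamma y-y|.
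\]
The first inequality holds because
$p(y-y')=\sum_{j=0}^{p-1}(1-\gamma^{jp^l})y$, and the second is
Step~1.  Since $\sum_l2/p^l\le4$, induction on $l$ gives
\[
|y-Ty|\le p^5|\gamma y-y|\qquad(y\in L_\infty).
\]
As in \cite[\S3.1]{T}, it follows that $T$ extends to the completion
$\widehat L_\infty$ with norm at most $p^5$, and that $\gamma-1$ has
an inverse of norm at most $p^5$ on $\ker T$.  After tensoring with
$\cO'$, the last statement also holds for $u\gamma-1$, for any
$u\in1+p^6\cO'$.

\emph{Step 3: characters of $\Gal(L_\infty/L)$.}  Let
$H=G_{L_\infty}$, and let $\kappa\colon G_L/H\to\Z_p$ send $\gamma$ to
$1$.  Let $u\in1+p^6\cO'$.  By Tate's almost \'etale theorem
\cite[\S3.2]{T}, the group $H^1(H,S)$ is killed by $p$.  So $p$ times
any class in $H^1(L,S(u^\kappa))$ is inflated from
\[
H^1(G_L/H,S^H(u^\kappa))=S^H/(u\gamma-1)S^H.
\]
By Step~2, for $y\in S^H$ the element $p^{10}y$ is congruent modulo
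$(u\gamma-1)S^H$ to $p^{10}Ty\in\cO_L\otimes\cO'$.  Thus $p^{11}$
times any class is represented by a cocycle that is trivial on $H$ and
whose value at $\gamma$ lies in $\cO_L\otimes\cO'$.  On
$\cO_L\otimes\cO'$ the operator $u\gamma-1$ is multiplication by
$u-1$.  Hence $p^{11}(u-1)$ kills $H^1(L,S(u^\kappa))$.

\emph{Step 4: the character $\eta$.}  Apply Step~3, with $u=1$, to the
cocycle $p^{-17}\log\eta$.  We obtain
\[
\log\eta(g)=\beta\,\kappa(g)+(g-1)y\qquad(g\in G_L),
\]
with $\beta\in p^6(\cO_L\otimes\cO')$ and $y\in p^6S$.  The element
$\exp(-y)$ is a basis of $S(\eta)$ on which $G_L$ acts by
$\exp(\beta\kappa)$.  Computing the Sen operator in this basis gives
$\beta=w(\eta)\log\chi(\gamma)$.  In particular $\beta\in p^6\cO'$,
and $S(\eta)\cong S(u^\kappa)$ for $u=\exp\beta$.  By Step~3, the
group $H^1(L,S(\eta))$ is killed by $p^{11}\beta$, which divides
$p^{n+12}w(\eta)$.
\end{proof}

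We now prove part (3) of Theorem~\ref{t:local}.  Below, the constants
$c_1,c_2,\dots$ are nonnegative integers that depend on neither $n$
nor $\nu$.

For $0\le j\le h$, let $M_j\subset\B_e\otimes\mu$ consist of the
elements whose image in $\B_\dR\otimes\mu$ has a pole of order at most
$j$ in the $\sigma$-component and no pole in the $\tau$-component.
These are Banach representations of $G_p$.  The fundamental exact
sequence $0\to\Q_p\to\B_e\to\B_\dR/\B_\dR^+\to0$ gives
\[
M_0=\mu,\qquad
M_j/M_{j-1}\cong\C_p(a'-j)\otimes_{K_p,\sigma}E.
\]
Since $a'-a=h$ and $b>b'$, the map $\phi$ sends $\lambda$ into $M_h$.

Choose a bounded open $G_p$-stable $\cO_E$-submodule
$M^\circ\subset M_h$ containing $\phi(\cO_E(\lambda))$, and put
$M_j^\circ=M^\circ\cap M_j$.  By the open mapping theorem,
$M_j^\circ/M_{j-1}^\circ$ is commensurable with
$\cO_{\C_p}(a'-j)\otimes_{\cO_p}\cO_E$.  After scaling, we may assume
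that $x$ and $y$ have coefficients in $\cO_E[\![\cG]\!]$.

Let $\nu\in\fX_n$ have values in $\cO'$, and assume for now that
neither weight of $\nu$ is an integer.  There is a constant $c_1$ such
that $\nu$ and $\chi$ are congruent to $1$ modulo $p^{17}$ on $G_L$,
where $L=K_{n+c_1}$.  By Lemma~\ref{l:tate}, there is a constant $c_2$
such that $p^{n+c_2}(w(\nu)+a'-j)$ kills
\[
H^1\bigl(L,(M_j^\circ/M_{j-1}^\circ)\otimes\cO'(\nu)\bigr)
\qquad(1\le j\le h).
\]
The product of these $h$ elements is $p^{h(n+c_2)}P(w(\nu))$.  By the
long exact sequences, this product carries
$H^1(L,M^\circ\otimes\cO'(\nu))$ into the image of
$H^1(L,M_0^\circ\otimes\cO'(\nu))$.

The $G_p$-module $\cO_E[\![\cG]\!]$ is induced from $G_L$.  So $x_\nu$
is the corestriction of a class $x_L\in H^1(L,\cO'(\lambda\nu))$.
Apply the preceding paragraph to $\phi x_L$ and corestrict.  We obtain
a class $x'\in H^1(K_p,M_0^\circ\otimes\cO'(\nu))$ such that
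\[
x'=p^{h(n+c_2)}P(w(\nu))\,\phi x_\nu=p^{h(n+c_2)}(\Psi x)_\nu
\quad\text{in }H^1(G_p,\B_e\otimes\mu\nu).
\]
The weights of $\mu\nu$ are not integers, so
$(\B_\dR/\B_\dR^+)\otimes\mu\nu$ has no $G_p$-invariants.  Therefore
$H^1(K_p,\mu\nu)$ injects into $H^1(G_p,\B_e\otimes\mu\nu)$, and the
equality $x'=p^{h(n+c_2)}(\Psi x)_\nu$ already holds in
$H^1(K_p,\mu\nu)$.

Now $M_0^\circ$ is a fixed lattice in $\mu$, and the Tate pairing is
integral on dual lattices.  Hence
\[
|\langle\Psi x,y\rangle(\nu)|\le p^{hn+c_3}.
\]
Every point of $\fX_n$ is a limit of points with nonintegral weights,
as one sees by twisting by $\exp(s\log\chi)$ for small $s$.  So the
bound holds on all of $\fX_n$.  This proves (3), and finishes the
proof of Theorem~\ref{t:local}.\qed

\end{document}
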